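# Irreducibility of the curves $\mathrm{Per}_n(0)$ and of Misiurewicz polynomials

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the curve $\mathrm{Per}_n(0)$ of quadratic rational maps with a critical point of period $n$ is irreducible over $\mathbb C$ for every $n$. This answers a question of Milnor from 1993. We also prove Milnor's conjecture on the irreducibility of the Misiurewicz polynomials of $z^d+c$ for every prime power $d$, every period, and every preperiod $m\ge4$. Both proofs use the fact that, on a large $p$-adic disc of parameters, Frobenius permutes the periodic points exactly as the dynamics does.

## 1. Introduction

A point has *type* $(m,n)$ under a map if it has exact preperiod $m$ and exact eventual period $n$. Put $f_c(z)=z^d+c$ and $a_i(c)=f_c^i(0)$.

Postcritically finite parameters are dynamical analogues of singular moduli. Sano [Sa] determined those that lie in CM fields, and Ingram–Mello [IM] and Zhang [Zh] proved finiteness over $\mathbb Q^{\rm ab}$. The basic missing piece of the analogy is a counterpart to the irreducibility of class polynomials and modular curves. Milnor proposed both a geometric and an arithmetic counterpart.

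### The geometric question

In the moduli space of quadratic rational maps, let $\mathrm{Per}_n(0)$ be the curve of maps with a critical point of exact period $n$. The question of its irreducibility goes back to Milnor [M1]. Ramadas [Ra] proved that it is irreducible *if* the $n$th Gleason polynomial is irreducible over $\mathbb Q$. Computations of Doyle, Fili and Tobin then give irreducibility for $n\le19$. Arfeux and Kiwi [AK] settled the analogous question for cubic polynomials.

**Theorem A.** *For every $n\ge1$, the curve $\mathrm{Per}_n(0)$ is irreducible over $\mathbb C$.*

### The arithmetic question

If $0$ has type $(m,n)$ under $f_c$ with $m\ge2$, then $a_{m+n-1}(c)=\zeta a_{m-1}(c)$ for a unique $d$th root of unity $\zeta\ne1$. Let $\mathcal M^\zeta_{m,n}$ be the set of such $c$. The *Misiurewicz polynomial* is
$$G^\zeta_{m,n}(c)=\prod_{x\in\mathcal M^\zeta_{m,n}}(c-x)\in\mathbb Z[\zeta][c].$$
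Milnor [M2] conjectured that $m$, $n$ and the order of $\zeta$ determine the Galois orbit of $c^{d-1}$. Benedetto and Goksel [BG] made the slightly stronger conjecture that $G^\zeta_{m,n}$ is irreducible over $\mathbb Q(\zeta)$. The two conjectures agree for $d=2$.

Goksel [G1, G2] and Buff, Epstein and Koch [BEK] proved Milnor's conjecture for prime powers $d$ when $n\le2$, and for $d=2,8$ when $n=3$. The stronger form is known for prime powers $d$ when $n=1$ [BG]. These proofs use Eisenstein-type criteria. For $n\ge4$, only individual computed cases were known.

**Theorem B.** *Let $d$ be a prime power and let $\zeta\neq1$ be a $d$th root of unity. Then $G^\zeta_{m,n}$ is irreducible over $\mathbb Q(\zeta)$ for all $m\ge4$ and all $n\ge1$. The same holds for $m=3$ if $d\ge5$ or $n\ge60$.*

Let $\mathcal V_{m,n}$ be the curve of quadratic rational maps with a critical point of type $(m,n)$. Buff, Epstein and Koch [BEK] conjectured that it is irreducible, and proved this for $n=1$.

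**Theorem C.** *The curve $\mathcal V_{m,n}$ is irreducible over $\mathbb C$ for all $m\ge4$ and all $n\geq 1$.*

We do not prove that Gleason polynomials are irreducible. Theorem A uses a weaker substitute, Proposition 2. Theorem B leaves open the case $m=2$, finitely many cases with $m=3$, and degrees that are not prime powers.

### Standard facts

Let
$$\Phi_n(c,z)=\prod_{j\mid n}(f_c^j(z)-z)^{\mu(n/j)}\in\mathbb Z[c,z]$$
be the dynatomic polynomial, and put $\nu=\deg_z\Phi_n$. We use the following results.

* **(F1)** The affine curve $Y=\{\Phi_n=0\}$ is smooth and irreducible over $\mathbb C$. See [DH, Bou] for $d=2$ and [GO] in general.
* **(F2)** Let $d=2$. The Gleason polynomial $G_n(c)=\Phi_n(c,0)$ is monic of degree $\nu/2$ and has simple roots. For each root $x$ there is a holomorphic function $c_x$ on $|\lambda|<1$, with $c_x(0)=x$ and $|c_x|\le2$, such that $f_{c_x(\lambda)}$ has an $n$-cycle of multiplier $\lambda$ [DH].
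* **(F3)** The Multibrot set $M_d$ lies in $|c|\le2^{1/(d-1)}$. There is a conformal isomorphism $\Psi:\{|y|>1\}\to\mathbb C\setminus M_d$ with $\Psi(y)\sim y$ at infinity [DH, EMS].

Section 5 also uses the arithmetic Hodge index theorem, which is stated there.

## 2. Periodic points over a large $p$-adic disc

Let $d=p^e$, normalize $|p|=1/p$, and put
$$\rho=p^{p/(p-1)}\ge4,\qquad r=\rho^{1/d}.$$
Let $\Xi=\{\xi\in\overline{\mathbb Q}_p:\xi^{d^n}=\xi\}$. Let $\Xi^*\subset\Xi$ consist of the $\nu$ elements of exact period $n$ under $\xi\mapsto\xi^d$.

Fix a $d$th root of unity $\zeta\neq1$, and let $E=\mathbb Q_p(\zeta,\Xi)$, with ring of integers $\mathcal O$. The extension $E/\mathbb Q_p(\zeta)$ is unramified, so $\zeta-1$ is a uniformizer of $E$. A power $\sigma$ of its Frobenius automorphism satisfies $\sigma\xi=\xi^d$ on $\Xi$.

We parametrize the family by a fixed point $w$, so that $c=w-w^d$. The next lemma lifts the familiar identification of $f_c$ modulo $p$ with Frobenius (compare [BFKP]) to a disc of radius $r>1$.

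**Lemma 1.** *There are power series*
$$z_\xi(w)=w+\xi+\sum_{j\ge1}b_{\xi,j}w^j\qquad(\xi\in\Xi),\qquad b_{\xi,j}\in E,\quad |b_{\xi,j}|\le r^{-j},$$
*such that, with $c=w-w^d$,*
$$\Phi_n(c,z)=\prod_{\xi\in\Xi^*}(z-z_\xi(w)),\qquad f_c(z_\xi)=z_{\xi^d}=\sigma(z_\xi).$$
*Each $z_\xi$ has exactly one zero $w_\xi$ in $|w|<r$. It lies in $\mathcal O$, is congruent to $-\xi$, and satisfies $\sigma w_\xi=w_{\xi^d}$.*

*Proof.* Let $\mathcal R$ be the ring of series $\sum b_jw^j\in E[[w]]$ with $|b_j|\le r^{-j}$. The substitution $z=w+x$ conjugates $f_c$ to
$$h(x)=x^d+\sum_{0<i<d}\binom di w^{d-i}x^i .$$
We claim that $h\in\mathcal R[x]$. If $p^2\mid\binom di$, this follows from $r^{d-i}\le p^2$. Otherwise $d/p$ divides $i$, so $r^{d-i}\le p$, and $p\mid\binom di$.

At $w=0$, the polynomial $h^n(x)-x$ becomes $x^{d^n}-x$, whose derivative is a unit at each $\xi\in\Xi$. Newton's method lifts each $\xi$ to a unique root $x_\xi\in\mathcal R$. Put $z_\xi=w+x_\xi$.

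Uniqueness gives $f_c(z_\xi)=z_{\xi^d}=\sigma(z_\xi)$. Thus $z_\xi$ has the same exact period as $\xi$, which gives the factorization of $\Phi_n$. Finally, $|z_\xi(w)-w-\xi|<1$ on $|w|<r$, so the claims about $w_\xi$ follow from Hensel's lemma. ∎

## 3. A connectedness theorem for Gleason polynomials

In Sections 3 and 4 we take $d=2$, so $r=2$.

**Proposition 2.** *If $G_n=PQ$ with $P,Q\in\mathbb Z[c]$ monic and nonconstant, then $P$ and $Q$ have a common root modulo some prime.*

*Proof.* Suppose instead that $\operatorname{Res}(P,Q)=\pm1$. Put
$$R(\lambda,c)=\prod_{\Phi_n(c,z)=0}\bigl(\lambda-(f_c^n)'(z)\bigr)\in\mathbb Z[\lambda,c].$$
As $c\to\infty$ in $\mathbb C$, every periodic point satisfies $|z|\sim|c|^{1/2}$. Hence $R$ has degree $n\nu/2$ in $c$, with leading coefficient $\pm2^{n\nu}$. Since $f_c$ permutes the roots of $\Phi_n$, we also have $R(0,c)=\pm2^{n\nu}G_n(c)^n$.

By Hensel's lemma,
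$$R=\pm2^{n\nu}\,\mathcal P\mathcal Q,\qquad \mathcal P(0,c)=P^n,\quad \mathcal Q(0,c)=Q^n,$$
with $\mathcal P,\mathcal Q\in\mathbb Z[\tfrac12][[\lambda]][c]$ monic. Such a lift of a coprime factorization is unique over $K[[\lambda]]$ for any field $K$. We compute it over $\mathbb C$ and over $E$.

*The complex place.* By (F2), each $c_x(\lambda)$ is a root of $R(\lambda,\cdot)$ of multiplicity at least $n$. Counting degrees and using uniqueness gives
$$\mathcal P=\prod_{P(x)=0}(c-c_x(\lambda))^n.$$
So the coefficients of $\mathcal P$ are bounded holomorphic functions on $|\lambda|<1$.

*The prime 2.* Put $u=2w$, so that $c=c(u)=u/2-u^2/4$. By Lemma 1, $2z_\xi\in u+2\mathcal O[[u]]$. The multiplier
$$\lambda_\xi(u)=\prod_{i=0}^{n-1}2z_{\xi^{2^i}}$$
therefore lies in $u^n+2\mathcal O[[u]]$.

Let $\xi\in\Xi^*$. Weierstrass preparation over $\mathcal O[[\lambda]]$ writes $\lambda_\xi(u)-\lambda$ as a unit times a distinguished polynomial $\Pi_\xi\in\mathcal O[[\lambda]][u]$ of degree $n$. At $\lambda=0$,
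$$\Pi_\xi(0,u)=\prod_{i=0}^{n-1}\bigl(u-2w_{\xi^{2^i}}\bigr).$$
Now $R(\lambda,c(u))=\prod_{\xi\in\Xi^*}(\lambda-\lambda_\xi(u))$ is a polynomial in $u$ of degree $n\nu$ with leading coefficient $\pm1$. By uniqueness in Weierstrass preparation,
$$R(\lambda,c(u))=\pm\prod_{\xi\in\Xi^*}\Pi_\xi .$$

The $w_\xi$ with $\xi\in\Xi^*$ are the $\nu$ distinct roots of $G_n(w-w^2)$. Let
$$S=\{\xi\in\Xi^*:P(w_\xi-w_\xi^2)=0\}.$$
Since $P$ has rational coefficients and $\sigma w_\xi=w_{\xi^2}$, the set $S$ is stable under squaring. Consequently
$$\prod_{\xi\in S}\Pi_\xi(0,u)=\prod_{\xi\in S}(u-2w_\xi)^n=(-4)^{n\deg P}P(c(u))^n.$$
Uniqueness of the lift over $E[[\lambda]]$ now gives
$$(-4)^{n\deg P}\,\mathcal P(\lambda,c(u))=\prod_{\xi\in S}\Pi_\xi\in\mathcal O[[\lambda]][u].$$

*Conclusion.* As a polynomial in $u$, the left side has coefficients in $\mathbb Z[\frac12][[\lambda]]\cap\mathcal O[[\lambda]]=\mathbb Z[[\lambda]]$. These coefficients are bounded on the complex unit disc. By Parseval's identity, a bounded power series on that disc with integer coefficients is a polynomial. Thus $\mathcal P\in\mathbb Q[\lambda,c]$, and likewise $\mathcal Q\in\mathbb Q[\lambda,c]$.

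Substitute $\lambda=(f_c^n)'(z)$. Then $\mathcal P$ and $\mathcal Q$ become regular functions on $Y$ whose product is zero. The first is nonzero at $(x,0)$ when $Q(x)=0$, and the second is nonzero at $(x,0)$ when $P(x)=0$. This contradicts (F1). ∎

## 4. Proof of Theorem A

Since $\mathrm{Per}_1(0)$ is a line, assume $n\ge2$. Consider the family
$$\phi_{c,t}(z)=\frac{cz^2+1}{tz^2+1},\qquad c\ne t,$$
with marked critical point $0$. It satisfies
$$\phi(z)-\phi(z')=\frac{(c-t)(z^2-z'^2)}{(tz^2+1)(tz'^2+1)}.\tag{1}$$
The map $\phi_{c,0}$ is conjugate to $f_c$.

Every quadratic rational map with a marked non-fixed critical point is conjugate to some $\phi_{c,t}$ or to some $\alpha+1/z^2$. The second family contains only finitely many maps of any given critical type, since for $\alpha=1$ the critical orbit $0,\infty,1,2,5/4,41/25,\dots$ is infinite. It therefore suffices to work in the $(c,t)$-plane.

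Write $\phi_{c,t}^i(0)=A_i/B_i$, where
$$A_1=B_1=1,\qquad A_{i+1}=cA_i^2+B_i^2,\qquad B_{i+1}=tA_i^2+B_i^2 .$$
Induction gives four facts:

* $A_i(0,0)=1$;
* $A_i(c,0)=a_i(c)/c$;
* the top homogeneous part of $A_i$ is $c^{2^{i-1}-1}$;
* over any field, $A_i$ and $B_i$ have no common zero with $c\ne t$.

**Lemma 3.** *The polynomial $A_n$ is squarefree over every algebraically closed field, of any characteristic.*

*Proof.* Let $W$ be an irreducible component of $A_n=0$. It suffices to find a point of $W$ where $\partial_cA_n\ne0$. Since $A_n(0,0)=1$, the curve $W$ is not the line $c=t$.

Suppose first that $W$ is the line $c=-1$. At the point $(-1,0)$, the pair $(A_i,\partial_cA_i)$ alternates between $(1,0)$ and $(0,1)$, so this point works.

Now suppose that $c+1\ne0$ in the function field of $W$. We claim that no place of this field has $|c|\le1<|t|$. At such a place, the element $y=\phi^2(0)=(c+1)/(t+1)$ would satisfy $0<|y|\le|t|^{-1}$. For $|z|=|y|$, formula (1) gives
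$$|\phi(z)-1|=|t||z|^2<1,\qquad |\phi^2(z)-y|\le|z|^2<|y|.$$
So $|\phi^{2j}(0)|=|y|$ for all $j\ge1$. This contradicts $\phi^{2n}(0)=0$ and proves the claim.

It follows that $c$ is nonconstant on $W$, and that $t$ is regular at any zero of $c$. Hence $W$ contains a point $(0,t_0)$, necessarily with $t_0\neq0$. At this point $B_{n-1}^2=A_n=0$. Thus $A_{n-1}\ne0$, and $\partial_cA_n=A_{n-1}^2\ne0$. ∎

The next lemma is a standard transversality statement. We include the argument, which is due to Thurston and Epstein.

**Lemma 4.** *If $(c,t)\in\mathbb C^2$, $c\ne t$ and $A_n(c,t)=0$, then $dA_n\ne0$ at $(c,t)$.*

*Proof.* Let $j$ be the exact period of $0$. Near the given parameter, $\phi^n(0)$ is a unit multiple of $\phi^j(0)$, because $\phi^j(z)=\phi^j(0)+O(z^2)$. So we may assume $j=n$.

For $1\le i\le n$, put $z_i=\phi^i(0)$, and let $\omega_i$ be the differential of $\phi^{n-i}$ at $z_i$. For a Möbius map $M$ near the identity, $M\circ\phi$ is conjugate by a scaling to a member of our family. If $dA_n=0$, differentiating $(M\circ\phi)^n(0)$ in $M$ therefore gives
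$$\sum_{i=1}^n\omega_i(v(z_i))=0$$
for every holomorphic vector field $v$ on $\mathbb P^1$. By Serre duality, there is a quadratic differential $q$, holomorphic except for at most simple poles at the $z_i$, with residues $\omega_i$. It is nonzero because $\omega_n\neq0$.

By the chain rule, $\phi_*q-q$ has no pole away from the two critical values, where its poles are at most simple. A nonzero quadratic differential has at least four poles, counted with multiplicity, so $\phi_*q=q$.

Put $\iota(z)=-z$. Then $q+\iota^*q=\phi^*\phi_*q=\phi^*q$, so $\int|q+\iota^*q|=2\int|q|$. Equality in the triangle inequality forces $\iota^*q/q$ to be a positive constant. Hence the poles of $q$ are symmetric under $\iota$.

But $\phi$ is injective on the cycle, so these poles can only be $0$ and $\infty$. This contradicts the fact that $q$ has at least four poles. ∎

To pass from $\mathbb Q$ to $\mathbb C$ we use a rational point at infinity. For $m=0$ this is Ramadas's idea [Ra].

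**Lemma 5.** *Let $n\ge2$, and let $m=0$ or $m\ge3$. There are $c,t\in\mathbb Q((s))$, with $t/c$ nonconstant, such that $0$ has type $(m,n)$ under $\phi_{c,t}$. Consequently, the locus of type $(m,n)$ has a geometric component fixed by $\operatorname{Gal}(\overline{\mathbb Q}/\mathbb Q)$.*

*Proof.* Let $\phi(z)=\beta+\delta/(z^2-1)$, where $\delta$ is a formal variable and $\beta\equiv-1\pmod\delta$. A scaling conjugates $\phi$ to a map $\phi_{c,t}$ with $t/c=1-\delta/\beta$.

When $1+y$ is a unit, put
$$\psi(y)=\bigl(1+\delta/(y-\beta)\bigr)^{1/2}\equiv1\pmod\delta .$$
Then $\phi(\pm\psi(y))=y$. For $\ell\ge1$, the equation $\phi(0)=-\psi^\ell(y)$ reads $\beta=\delta-\psi^\ell(y)$. It can be solved for $\beta$ by $\delta$-adic iteration.

For $m=0$, take $y=0$, $\ell=n-1$ and $\delta=s$. The critical orbit is
$$0\mapsto-\psi^{n-1}(0)\mapsto\psi^{n-2}(0)\mapsto\cdots\mapsto0.$$
Its period is exactly $n$, since the intermediate points are congruent to $\pm1$.

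For $m\ge3$, take $\ell=m+n-3$ and work in $\mathbb Q[[\delta,y-y_0]]$. Here $y_0=1/3$ if $n=2$, and $y_0=0$ otherwise. We impose the further equation $\phi(y)=-\psi^{n-1}(y)$, which is
$$-\frac{\delta y^2}{1-y^2}=\psi^{n-1}(\psi^{m-2}(y))-\psi^{n-1}(y).$$
Apply $n-1$ times the identity
$$\psi(y')-\psi(y)=\frac{-\delta\,(y'-y)}{(y'-\beta)(y-\beta)(\psi(y')+\psi(y))}.$$
The equation becomes
$$\Bigl(\frac{2y}{1-y}\Bigr)^2=(-\delta/8)^{n-2}(1+O(\delta)).$$
Put $\delta=-8s^2$ and take square roots. The implicit function theorem gives a solution $y\in y_0+s\mathbb Q[[s]]$.

The point $y$ has exact period $n$, as before. The point $\phi^{m-1}(0)=\psi^{n-1}(y)$ is the negative of a point of this cycle. It is therefore not periodic, while its image is. So $0$ has type $(m,n)$.

Finally, the point $(c,t)$ is not algebraic over $\mathbb Q$, so it lies on exactly one geometric component. The Galois group, acting on the coefficients of Laurent series, fixes the point and hence that component. ∎

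**Proof of Theorem A.** The top homogeneous part of $A_n$ is a power of $c$. Hence every nonconstant factor of $A_n$ in $\mathbb Z[c,t]$ is, up to sign, monic of positive degree in $c$. Group the irreducible factors according to the generic period of $0$. By Lemma 3 this gives
$$A_n=\prod_{j\mid n,\ j>1}H_j ,$$
and Möbius inversion gives $H_n(c,0)=G_n(c)$. We must show that $H_n$ is irreducible over $\mathbb C$.

Suppose that $H_n=H'H''$, with $H',H''\in\mathbb Z[c,t]$ nonconstant and monic in $c$. By Proposition 2, there are a prime $\ell$ and an element $x\in\overline{\mathbb F}_\ell$ with
$$H'(x,0)=H''(x,0)=0.$$
Since $A_n(0,0)=1$, we have $x\ne0$. So the corresponding maximal ideal $\mathfrak m\subset\mathbb Z[c,t]$ does not contain $c-t$.

Let $\mathfrak q\subset\mathfrak m$ be a minimal prime over $(H',H'')$. By Krull's theorem it has height at most two. There are two cases.

* If $\mathfrak q\cap\mathbb Z=0$, then $H'$ and $H''$ have a common complex zero with $c\neq t$. This contradicts Lemma 4.
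* If $\ell\in\mathfrak q$, then $\mathfrak q/(\ell)$ has height at most one in $\mathbb F_\ell[c,t]$. So $H'$ and $H''$ have a common nonconstant factor modulo $\ell$. This contradicts Lemma 3.

Thus $H_n$ is irreducible over $\mathbb Q$, and the Galois group permutes its geometric components transitively. By Lemma 5 it fixes one of them, so there is only one. ∎

## 5. Proof of Theorem B

Let $d=p^e$, $m\geq2$, $k=m-1$ and $\mathcal M=\mathcal M^\zeta_{m,n}$. Put
$$N=\begin{cases}d^k,&n\nmid k,\\ d^k-1,&n\mid k.\end{cases}$$
A parameter $c$ lies in $\mathcal M$ exactly when $\zeta a_k(c)$ is a nonzero point of exact period $n$. The elements of $\mathcal M$ are algebraic integers.

### 5.1. Local factors

Fix an embedding $\overline{\mathbb Q}\subset\overline{\mathbb Q}_p$. For $\xi\in\Xi^*$ put
$$W_\xi=\{w:\ |w|<r,\ \ \zeta a_k(w-w^d)=z_\xi(w)\ne0\}.$$
By Lemma 1, these sets partition the preimage of $\mathcal M$ under $w\mapsto w-w^d$. In particular they lie in $|w|\le1$. The next lemma is a version of the Eisenstein arguments in [G1, BEK, BG].

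**Lemma 6.** *The set $W_\xi$ is a single Galois orbit over $E$, of size $N$. Hence $|\mathcal M|=\nu N/d$.*

*Proof.* Choose $\xi'\in\Xi^*$ with $\xi'^{d^k}=\xi$, and put $w_0=w_{\xi'}$. Regard $a_k$ as a function of $w$. Modulo the maximal ideal of $\mathcal O$ we have $a_k\equiv w-w^{d^k}$, so
$$\zeta a_k-z_\xi\equiv-(w-w_0)^{d^k}.$$
We also have the exact identity
$$\zeta a_k-z_\xi=(\zeta-1)a_k+\bigl(f_c^k(0)-f_c^k(z_{\xi'})\bigr).$$
The last bracket vanishes to order at least two at $w_0$.

If $n\nmid k$, the value of $a_k$ at $w_0$ is congruent to $\xi-\xi'$, a unit. The Weierstrass polynomial of $\zeta a_k-z_\xi$ in the variable $w-w_0$ is then Eisenstein of degree $d^k$.

If $n\mid k$, then $a_k$ vanishes at $w_0$ with unit derivative. The Weierstrass polynomial is then $w-w_0$ times an Eisenstein polynomial of degree $d^k-1$.

A common zero of $a_k$ and $z_\xi$ exists only when $n\mid k$, and is then $w_0$. So $W_\xi$ is the set of roots of the Eisenstein factor. The count follows because each $c$ with $|c|\le1$ has $d$ distinct preimages $w$. ∎

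### 5.2. The Hodge index theorem

Let $C$ be a smooth, projective, geometrically irreducible curve over a number field $L$. Let $Z=\sum\epsilon_PP$ be a divisor of degree zero with rational coefficients, supported on $C(L)$. Choose a local parameter $\tau_P\in L(C)$ at each point of the support.

For a place $v$ of $L$, let $|\cdot|_v$ extend a standard absolute value of $\mathbb Q$, and put $\kappa_v=[L_v:\mathbb Q_v]/[L:\mathbb Q]$. Let $C_v$ be the associated Riemann surface or Berkovich curve over $\mathbb C_v$. See [Th] for potential theory in the latter case.

Consider functions $g$ on $C_v\setminus\operatorname{supp}Z$ with expansions
$$g=-\epsilon_P\log|\tau_P|_v+\gamma_P(g)+o(1)\qquad\text{at each }P,$$
and put $I(g)=\sum_P\epsilon_P\gamma_P(g)$. There is a harmonic function $u_v$ of this form, unique up to an additive constant. The number $-I(u_v)$ is Néron's local pairing of $Z$ with itself, regularized by the $\tau_P$ [Gr]. It vanishes for almost all $v$.

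The Hodge index theorem of Faltings and Hriljac [Fa, Hr] says that
$$\sum_v\kappa_vI(u_v)\le0.\tag{2}$$
Indeed, the sum is a negative multiple of the Néron–Tate height of $Z$. We use (2) with Green functions of subdomains, in the spirit of Bost [Bos].

Let $\Sigma_v\subset C_v$ be nonempty and disjoint from $\operatorname{supp}Z$. Assume it is a compact real-analytic curve if $v\mid\infty$, and a finite set of type 2 points otherwise. Let $h$ be the continuous function on $C_v$ that equals $u_v$ on $\Sigma_v$ and is harmonic elsewhere. Put $g_v=u_v-h$.

Normalize the Laplacian so that $\Delta u_v=\sum\epsilon_P\delta_P$. Since $\Delta h$ is supported on $\Sigma_v$,
$$I(u_v)-I(g_v)=\int h\,\Delta u_v=\int u_v\,\Delta h=\int h\,\Delta h\ge0.\tag{3}$$

### 5.3. The main inequality

Fix $\eta>0$. For $x\in M_d$, let $\Lambda(x)\ge1$ be an upper bound for $|f_c'(z)|$, over all $c$ with $|c-x|\le\eta^2$ and all periodic points $z$ of $f_c$.

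**Proposition 7.** *Let $X\subset\mathcal M$ be nonempty and stable under $\operatorname{Gal}(\overline{\mathbb Q}/\mathbb Q(\zeta))$. Put $\theta=|X|/|\mathcal M|$. Then*
$$\frac{nN}{d}\bigl((1-\theta)\log\rho-\theta\eta\bigr)\le\operatorname{Av}\log\frac{1+\Lambda(x)^n}{\eta^2},\tag{4}$$
*where $\operatorname{Av}$ averages over $x\in X$ and over the complex embeddings of a number field containing $X$.*

*Proof.* Let $C$ be the smooth completion of $Y$. It is geometrically irreducible by (F1), and $c:C\to\mathbb P^1$ has degree $\nu$.

Let $\mathcal X\subset Y$ consist of the pairs $(x,y)$, where $x\in X$ and $y$ is any of the $n$ points of the cycle on which the critical orbit of $f_x$ lands. Put
$$Z=\sum_{P\in\mathcal X}P-\alpha\,c^*(\infty),\qquad\alpha=\frac{|\mathcal X|}{\nu}=\frac{n\theta N}{d}.$$
Take $L$ large enough to contain $\zeta$ and to define all the points and local parameters below.

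Write $F=f_c^n(z)-z$. At $P=(x,y)\in\mathcal X$ we have $F_z(P)\equiv-1\pmod p$, so we may take
$$\tau_P=(c-x)/F_z(P).$$
At a pole $P$ of $c$ of order $j$, choose $\tau_P$ with $c\sim\tau_P^{-j}$.

**Step 1: the boundaries.** Put $\eta_v=\eta$ for $v\mid\infty$, $\eta_v=\log\rho$ for $v\mid p$, and $\eta_v=0$ otherwise.

For finite $v$, let $\Sigma_v$ be the preimage under $c$ of the type 2 point given by the disc $|c|_v\le e^{\eta_v}$. For $v\mid\infty$, let $\Sigma_v$ be the preimage of the curve $\Psi(\{|y|=e^\eta\})$.

On the outer region, which contains the poles of $c$, the function $g_v$ equals $-\alpha(\log|c|_v-\eta_v)$ for finite $v$. It equals $-\alpha(\log|\Psi^{-1}(c)|-\eta)$ for infinite $v$. So $\gamma_P(g_v)=\alpha\eta_v$ at each pole of $c$, and
$$I(g_v)=\sum_{P\in\mathcal X}\bigl(\gamma_P(g_v)-\alpha\eta_v\bigr).\tag{5}$$
Call the rest of $C_v\setminus\Sigma_v$ the inner region. There $g_v$ is superharmonic, and it is nonnegative by the minimum principle.

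**Step 2: analytic discs.** Let $\varphi$ be an analytic map from $|w|<r_0$ into the inner region, with $\varphi(0)=P\in\mathcal X$ and $(\tau_P\circ\varphi)'(0)=1$. The minimum principle gives $g_v\circ\varphi\ge\log(r_0/|w|)$. Hence
$$\gamma_P(g_v)\ge\log r_0.\tag{6}$$
Since $P$ is a smooth point of $F=0$, any analytic disc in $F=0$ through $P$ lies in $Y$.

**Step 3: finite places $v\nmid p$.** Let $b$ be whichever of $F_c(P)$ and $F_z(P)$ has the larger absolute value. Since $x$ and $y$ are integral, the polynomial
$$b^{-2}F(x+bU,\,y+bV)=\frac{F_c(P)}{b}U+\frac{F_z(P)}{b}V+\cdots$$
has $v$-integral coefficients. One of its linear coefficients is $1$.

By the implicit function theorem, it vanishes along integral power series $U(w),V(w)$ without constant term, with $U'(0)=F_z(P)/b$. This gives a disc of radius $1$ as in Step 2, lying over $|c-x|_v<1$. Therefore
$$\gamma_P(g_v)\ge0.\tag{7}$$

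**Step 4: infinite places.** The classical distortion bound for univalent maps of the exterior disc is $|\Psi'(y)|\ge1-|y|^{-2}$ [Du, Ch. 4]. Integrating it shows that $\Psi(\{|y|\geq e^\eta\})$ has distance at least $e^\eta+e^{-\eta}-2\ge\eta^2$ from $M_d$. So everything over $|c-x|<\eta^2$ lies in the inner region.

Solve the differential equation $\dot c=F_z$, $\dot z=-F_c$ in complex time, starting at $P$. The solution stays on $F=0$. As long as $|c-x|<\eta^2$, the periodic point $z$ stays bounded and $|\dot c|\le1+\Lambda(x)^n$.

The solution therefore exists, and remains in the inner region, on the disc of radius $\eta^2/(1+\Lambda(x)^n)$. By (6),
$$\gamma_P(g_v)\ge-\log\frac{1+\Lambda(x)^n}{\eta^2}.\tag{8}$$

**Step 5: places $v\mid p$.** Use an embedding into $\overline{\mathbb Q}_p$ that induces $v$. Let $S$ be the set of $\xi\in\Xi^*$ for which $W_\xi$ meets the preimage of $X$. By Lemma 6, this preimage is exactly $\bigcup_{\xi\in S}W_\xi$.

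Any extension of $\sigma$ to $\overline{\mathbb Q}_p$ preserves $X$ and maps $W_\xi$ to $W_{\xi^d}$. So $S$ is stable under $\xi\mapsto\xi^d$.

For $\xi\in S$, the map
$$\varphi_\xi(w)=(w-w^d,\,z_\xi(w))$$
sends $|w|<r$ into the inner region, since $r^d=\rho$. It sends all $nN$ points of
$$T_\xi=\bigcup_{i=0}^{n-1}W_{\xi^{d^i}}$$
into $\mathcal X$. This is because $\xi^{d^i}\in S$, and $z_\xi$ lies in the same cycle as $z_{\xi^{d^i}}$. The minimum principle now gives
$$g_v(\varphi_\xi(w))\ge\sum_{w'\in T_\xi}\log\frac r{|w-w'|}.$$

Every $P\in\mathcal X$ equals $\varphi_\xi(w_0)$ for some $\xi\in S$ and $w_0\in T_\xi$. The derivative $(\tau_P\circ\varphi_\xi)'(w_0)=(1-dw_0^{d-1})/F_z(P)$ is a unit, and $T_\xi$ lies in $|w|\le1$. Letting $w\to w_0$, we get
$$\gamma_P(g_v)\ge nN\log r=\frac{nN}d\log\rho.\tag{9}$$

**Step 6: summation.** Insert (7)–(9) into (5), and apply (3) and (2). Since $\sum_{v\mid p}\kappa_v=\sum_{v\mid\infty}\kappa_v=1$, dividing by $|\mathcal X|$ gives
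$$\frac{nN}{d}\log\rho-\operatorname{Av}\log\frac{1+\Lambda(x)^n}{\eta^2}-\alpha(\log\rho+\eta)\le0.$$
This is (4). ∎

### 5.4. End of the proof

By the known cases [BG, BEK], we may assume $n\ge2$, and $n\ge4$ if $d=2$. Suppose that $G^\zeta_{m,n}$ is reducible. We can then choose $X$ with $\theta\le1/2$, and (4) gives
$$\frac N{2d}(\log\rho-\eta)\le\frac1n\operatorname{Av}\log\frac{1+\Lambda(x)^n}{\eta^2}.\tag{10}$$

The largest modulus $B$ on a cycle of $f_c$ satisfies $B^d-B\le|c|$. If $|c|\le2^{1/(d-1)}+\eta^2$, this implies $B^{d-1}\le2+\eta^2$. So we may always take $\Lambda=d(2+\eta^2)$.

In Cases 1 and 2 take $\eta=1/3$. Then $\Lambda=19d/9$ and $\log\rho-\eta>1.05$.

*Case 1: $d=2$ and $m\ge4$.* Since $n\ge4$, we have $N\ge8$. The left side of (10) exceeds $2.1$. The right side is less than $1.45+2.2/n\le2$, a contradiction.

*Case 2: $d\ge3$ and $m\ge4$, or $d\ge5$ and $m=3$.* The right side of (10) is at most
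$$\tfrac12\log\bigl(9(1+\Lambda^2)\bigr)<\log(6.5d).$$
The left side is larger in each of the following ranges.

* If $m\ge4$, it exceeds $0.525(d^2-1/d)>\log(6.5d)$.
* If $m=3$ and $d\ge8$, it exceeds $0.525(d-1/d)>\log(6.5d)$.
* If $m=3$ and $d\in\{5,7\}$, then $\log\rho-\eta>1.67$, so it exceeds $4>\log45.5$.

*Case 3: $m=3$, $d\le4$ and $n\ge60$.* Here $N=d^2$. Take $\eta=1/50$. The right side of (10) is at most
$$\operatorname{Av}\log\Lambda+\frac{\log5000}{60}<\operatorname{Av}\log\Lambda+0.143.$$
For $d=3,4$ this is less than $2.23$, while the left side exceeds $2.4$.

For $d=2$ use the sharper bound
$$\Lambda(x)=1+\sqrt{1+4\eta^2+4|x|}.$$
Each $x\in X$ is an algebraic unit because $n\ge2$ ([G1]; see also [BG, Theorem 1.4]). Hence $\operatorname{Av}\log|x|=0$. Moreover $1/4\le|x|\le2$ in every embedding, since for $|x|<1/4$ the critical orbit converges to a fixed point.

The function $\log\Lambda$ is convex in $\log|x|$, and $0=\frac23\log2+\frac13\log\frac14$. Therefore
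$$\operatorname{Av}\log\Lambda\le\tfrac23\log\bigl(1+\sqrt{9.0016}\bigr)+\tfrac13\log\bigl(1+\sqrt{2.0016}\bigr)<1.22.$$
So the right side of (10) is less than $1.363$. The left side is $\log4-0.02>1.366$. This contradiction completes the proof of Theorem B. ∎

In particular, in the range of Theorem B every $c\in\mathcal M^\zeta_{m,n}$ has degree exactly $[\mathbb Q(\zeta):\mathbb Q]\,\nu N/d$ over $\mathbb Q$.

## 6. Proof of Theorem C

Let $d=2$, $m\ge4$ and $k=m-1$. By [BEK] we may assume $n\ge2$. As in Section 4, it suffices to consider the closure $V$, in $\{c\ne t\}$, of the locus where $0$ has type $(m,n)$ under $\phi_{c,t}$.

Let $W$ be a geometric component of $V$. It is not the line $c=0$, since those maps are conjugate to $\alpha+1/z^2$ and generically have infinite critical orbits.

We first show that $W$ meets $t=0$. If $t/c$ is nonconstant on $W$, choose a place of $\mathbb C(W)$ where it vanishes. Otherwise choose a pole of $c$. In both cases $|t|\le|c|=|c-t|$.

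If $|c|<1$, then by (1) the map $\phi$ strictly contracts the disc $|z|\le1$ into itself. If $|c|>1$, it strictly contracts the disc $|z|\ge1$ into itself, in the coordinate $1/z$. Both discs contain $\phi(0)=1$, so either case would force $n=1$.

Hence $|c|=1$ and $|t|<1$. The place is therefore centered at a point $(x,0)\in W$ with $x\neq0$.

The curve $V$ is contained in
$$\Gamma=\{A_{k+n}B_k+A_kB_{k+n}=0\}.$$
On $t=0$ the equation of $\Gamma$ becomes $(a_{k+n}+a_k)/c$, which has simple roots (see [BEK, §3]). So $\Gamma$ is smooth at $(x,0)$.

The critical point of $f_x$ has either type $(m,j)$ with $j\mid n$, or type $(0,j)$ with $j\mid\gcd(k,n)$. In each case the locus of that type is a curve through $(x,0)$ contained in $\Gamma$. By smoothness it agrees with $W$ near $(x,0)$. Thus $x\in\mathcal M^{-1}_{m,n}$, and $W$ is the only component of $V$ through $(x,0)$.

By Theorem B, the Galois group acts transitively on $\mathcal M^{-1}_{m,n}$. It therefore acts transitively on the components of $V$. By Lemma 5 it fixes one of them, so $V$ is irreducible. ∎
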